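# The minimax rate for estimating a mixture of k arbitrary Gaussians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rate for estimating the mixing distribution of a mixture of $k$ Gaussians in $\mathbb R^d$ when the weights, means and covariance matrices are all unknown. For every $k\ge2$ and all $n\ge d$, the rate is
$$(d/n)^{1/(4k)}+n^{-1/(8k-4)},$$
up to constants depending only on $k$. No separation, minimum weight or boundedness is assumed. In fixed dimension, the local minimax rate around a mixture with $k_0<k$ components is $n^{-1/(8(k-k_0)+4)}$. We also show that two mixtures at total variation distance $\xi$ have components at average total variation distance $O_k(\xi^{1/(4k-2)})$, in every dimension, and that this exponent is optimal.

## 1. Introduction

### Setting

Write $\mathcal N_\theta$ for the Gaussian law with parameter $\theta=(\mu,\Sigma)$, where $\Sigma\succ0$. Let $\mathcal G_{k,d}$ be the set of probability measures on such parameters with at most $k$ atoms. We observe $n$ independent draws from $P_G=\int\mathcal N_\theta\,dG(\theta)$ and wish to estimate $G$.

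Define $P_\nu$ in the same way for a finitely supported signed measure $\nu$. With $H$ ranging over half-spaces, put
$$K(\nu)=\sup_H|P_\nu(H)|,\qquad \kappa(\theta,\theta')=\sup_H|\mathcal N_\theta(H)-\mathcal N_{\theta'}(H)|.$$
These are affine-invariant versions of the Kolmogorov distance. Let $W_p$ be the Wasserstein distance with ground metric $\kappa$.

On bounded parameter sets this is the usual loss. Put $\|\theta\|=|\mu|+\|\Sigma\|_{\rm op}$. If $B^{-1}I\preceq\Sigma\preceq BI$, then for every $\theta'$,
$$\kappa(\theta,\theta')\asymp_B 1\wedge\|\theta-\theta'\|.\tag{1}$$
To see this for $d=1$, normalize $\theta=(0,1)$. The two parameter derivatives of the distribution function are linearly independent, and $\kappa\to0$ forces $\theta'\to\theta$. For general $d$, take the supremum over the projections $\theta_u=(u\cdot\mu,\,u^T\Sigma u)$ with $|u|=1$.

We also use $\tau(\theta,\theta')=\mathrm{TV}(\mathcal N_\theta,\mathcal N_{\theta'})$ and the corresponding distance $W_1^\tau$. In fixed dimension, $\tau\asymp\kappa$.

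### Previous results

Heinrich and Kahn [HK] found the local minimax rate $n^{-1/(4(k-k_0)+2)}$ for strongly identifiable families with one compact real parameter. They asked about multivariate and non-compact parameter sets. The full Gaussian family is multivariate and non-compact, and the heat equation also destroys its strong identifiability.

The following sharp rates were known. The first four assume bounded parameters.

| Covariances | Rate | Source |
|---|---|---|
| known, $d=1$ | $n^{-1/(4k-2)}$ | [HK], [WY] |
| known | $(d/n)^{1/4}+n^{-1/(4k-2)}$ | [DWYZ] |
| unknown but equal, $d=1$ | $n^{-1/(4k)}$ | [WY] |
| unknown but equal | $(d/n)^{1/(4k)}$ | [Bui] |
| unequal, $k=2$, $d=1$, weights bounded below | $n^{-1/12}$ | [HP]; see also [MH] |

For unequal covariances and general $k$, Moitra and Valiant [MV] gave polynomial upper bounds. Hardt and Price [HP] gave the lower bound $n^{-1/(6k-2)}$ in their parameter distance.

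Ho and Nguyen [HN] studied pointwise rates, and Zhang and Zhang [ZZ] recently determined the exponent in those rates. The uniform minimax rate is listed as open in [MH] and [ZZ]. It was unknown even for $d=1$ and $k=3$.

### New results

**Theorem 1.** For every $k\ge2$ and all $n,d\ge1$,
$$\inf_{\hat G}\sup_{G\in\mathcal G_{k,d}}\mathbb E\,W_1(\hat G,G)\ \asymp_k\ 1\wedge\Big[(d/n)^{1/(4k)}+n^{-1/(8k-4)}\Big].$$
For $B>1$, the same rate holds with ground metric $\|\cdot\|$ on the subclass where $|\mu|\le B$ and $B^{-1}I\preceq\Sigma\preceq BI$. The constants then depend on $k$ and $B$.

Equivalently, accuracy $\varepsilon$ requires $\Theta_k(d\varepsilon^{-4k}+\varepsilon^{-(8k-4)})$ observations. Once $d\ge n^{(k-1)/(2k-1)}$, unequal covariances cost no more than a common unknown one.

For $\delta>0$, let $\mathcal G_{k,d}(k_0,\delta)$ consist of those $G\in\mathcal G_{k,d}$ that have $k_0$ atoms of weight at least $\delta$ at mutual $\kappa$-distance at least $\delta$.

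**Theorem 2.** Let $1\le k_0<k$, $s=k-k_0+1$ and $0<\delta\le k^{-2}$. The minimax $W_1$ risk over $\mathcal G_{k,d}(k_0,\delta)$ is
$$\asymp_{k,\delta}\ 1\wedge\Big[(d/n)^{1/(4s)}+n^{-1/(8s-4)}\Big].$$
Moreover, fix $d$ and a measure $G_*$ with exactly $k_0$ atoms. On every sufficiently small $W_1$-ball around $G_*$ in $\mathcal G_{k,d}$, the minimax risk has order $n^{-1/(8(k-k_0)+4)}$ as $n\to\infty$.

Theorem 1 is the case $k_0=1$.

**Theorem 3.** For all $d$ and all $G,G'\in\mathcal G_{k,d}$,
$$W_{4k-2}(G,G')^{4k-2}\le C_k\,K(G-G'),\qquad W_1^\tau(G,G')^{4k-2}\le C_k\,\mathrm{TV}(P_G,P_{G'}).$$
For $k\ge2$, the power $4k-2$ cannot be lowered in either inequality.

Dimension-free identifiability in total variation underlies robust learning of Gaussian mixtures [LM], [B+], but those works do not determine the exponent.

**Scope.** The estimator is not claimed to be computationally efficient, and the constants come from compactness. For the loss $W_1^\tau$ we determine the minimax rate only in fixed dimension. Hardt and Price also state a lower bound with a factor $\log d$, for a different loss that asks for covariance entries to accuracy $\varepsilon^2$. No such factor occurs for our loss.

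**Plan.** Sections 2 and 3 turn the zero-counting argument of Kalai, Moitra and Valiant [KMV] into a sharp inequality that is uniform over colliding and escaping components. This alone gives only the rate $(d/n)^{1/(8k-4)}$. Section 4 shows that a pilot estimate determines a subspace of bounded dimension in which the remaining ambiguity can be resolved. The covariances may differ in all directions, so principal components do not supply this subspace. We find it by evaluating Laplace transforms along complex isotropic lines. Section 5 gives the estimator and Section 6 the lower bounds.

Constants $c,C$ never depend on $d$ or $n$. We write $o=(0,I)$.

## 2. Sums of Gaussian exponentials

For $z=(a,v)\in\mathbb R^2$, put
$$e_z(t)=\exp(at+vt^2/2),\qquad \rho(z)=|a|+|v|^{1/2}.$$
If $v>0$, then $e_z$ is the Laplace transform of the normal density $\varphi_z$ with mean $a$ and variance $v$.

An *$N$-sum* is an expression $F=\sum_{i=1}^Nc_ie_{z_i}$ with real coefficients $c_i$ and real *nodes* $z_i$, which may coincide. Distances between nodes are measured by $\rho(z-z')$. We write $F_J$ for the partial sum over $i\in J$, and $[t^j]F$ for the $j$th Taylor coefficient. Put
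$$|F|_r=\max_{0\le j\le r}|[t^j]F|,\qquad \|F\|_R=\max_{t\in\mathbb C,\ |t|\le R}|F(t)|,\qquad \|F\|_*=\max_{-1\le t\le1}|F(\mathrm it)|.$$

We use two symmetries. Multiplication by $e_{-z}$ translates the nodes, and for bounded $z$ it changes $|F|_r$ and $\|F\|_R$ by bounded factors. Passing to $F(t/\lambda)$ divides all distances by $\lambda$.

**Lemma 1.** Let $\zeta_1,\dots,\zeta_q$ be distinct nodes. Let $p_l$ be real polynomials, not all zero, with $\deg p_l\le2N_l-2$ and $N_l\ge1$. Put $N=\sum N_l$ and $\Phi=\sum p_le_{\zeta_l}$. Then $|\Phi|_{2N-2}>0$.

If all the nodes have positive variance, then $f=\sum p_l(-\partial)\varphi_{\zeta_l}$ has at most $2N-2$ sign changes.

*Proof.* We first bound the sign changes. Such a bound is preserved under pointwise limits, so we may assume $v_1<\dots<v_q$. Gaussian convolution does not increase the number of sign changes of a finite signed measure. This classical fact follows by discretization from Descartes' rule for exponential sums.

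If $q=1$, then $f$ is a Gaussian times a polynomial of degree at most $2N-2$. If $q>1$, write
$$f=\varphi_{(0,v_1)}*\big(g+p_1(-\partial)\delta_{a_1}\big),\qquad g=\sum_{l\ge2}p_l(-\partial)\varphi_{(a_l,v_l-v_1)}.$$
By induction, $g$ has at most $2(N-N_1)-2$ sign changes. Replace $p_1(-\partial)\delta_{a_1}$ by finite differences on $2N_1-1$ points in a short interval, and set $g$ to zero on that interval. Inserting $2N_1-1$ consecutive terms into a sign sequence adds at most $2N_1$ changes. Convolving and then shrinking the interval proves the bound.

For the first assertion, translate the nodes so that their variances are positive. We have $\Phi\ne0$, because the nonzero term with lexicographically largest $(v_l,a_l)$ dominates as $t\to+\infty$. Since $\Phi$ is the Laplace transform of $f$, also $f\ne0$. A polynomial of degree at most $2N-2$ with the same sign pattern as $f$ has positive integral against $f$. So some moment of $f$ of order at most $2N-2$ is nonzero. ∎

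**Lemma 2.** Fix $N$ and $B,R,\delta>0$, and put $r=2N-2$. There is a constant $C$ such that every $N$-sum $F$ satisfies the following. In (b) and (c), the nodes in $J$ are at distance at least $\delta$ from all the other nodes.

* (a) If $\rho(z_i)\le B$ for all $i$, then $\|F\|_R\le C|F|_r$.
* (b) If $\rho(z_i)\le B$ for all $i$, then $\|F_J\|_R\le C|F|_r$.
* (c) If $\rho(z_i)\le B$ for $i\in J$, with the other nodes unrestricted, then $\|F_J\|_R\le C\|F\|_*$.

*Proof.* **Limits of sums.** Consider a sequence of sums $F^n$ whose nodes converge. Let $\zeta_l$ be the distinct limits, and let $J_l$ index the nodes tending to $\zeta_l$. Suppose that, for each $n$, the $F^n_{J_l}$ are not all zero. Suppose also that (a) is known for sums of length $|J_l|$.

Put $r_l=2|J_l|-2$ and $H_l^n=e_{-\zeta_l}F^n_{J_l}$. The nodes of $H_l^n$ lie within $\lambda_n$ of zero, where $0<\lambda_n\to0$. Apply (a) to $H_l^n(t/\lambda_n)$. For large $n$, Cauchy's estimate gives
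$$|[t^j]H_l^n|\le C\lambda_n^{\,j-r_l}|H_l^n|_{r_l}\qquad(j\ge0).$$
Multiply $F^n$ by a scalar so that $\max_l|H_l^n|_{r_l}=1$. Along a subsequence, locally uniformly on $\mathbb C$,
$$F^n_{J_l}\to p_le_{\zeta_l},\qquad \deg p_l\le2|J_l|-2,\qquad\text{not all }p_l\text{ zero}.\tag{2}$$

**Parts (a) and (b).** We use induction on $N$. The case $N=1$ is clear.

Suppose (b) fails for a proper nonempty $J$. Then $\|F^n_J\|_R>n|F^n|_r$ along a sequence with convergent nodes. By separation, $J$ is a union of sets $J_l$, and each $|J_l|<N$. So (2) applies. It makes $\|F_J^n\|_R$ bounded, while $|F^n|_r$ has a positive limit by Lemma 1. This is a contradiction.

For (a), translate so that $z_1=0$, and let $\lambda\le2B$ be the diameter of the nodes. The case $\lambda=0$ is clear. Otherwise the nodes of $\tilde F(t)=F(t/\lambda)$ have diameter one, so they split into two nonempty groups at distance at least $1/N$. Applying (b) to both groups gives
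$$\|\tilde F\|_{4BR}\le C|\tilde F|_r\le C\lambda^{-r}|F|_r.\tag{3}$$
For $j>r$, Cauchy's estimate now yields
$$R^j|[t^j]F|\le C\lambda^{j-r}(4B)^{-j}|F|_r\le C2^{-j}|F|_r.$$
Summing proves (a), which is also the remaining case of (b).

**Part (c).** Suppose $\|F_J^n\|_R>n\|F^n\|_*$. Pass to a subsequence along which each node either converges or tends to infinity. Let $J'\supset J$ index the convergent nodes, and apply (2) to $F^n_{J'}$. After normalization, $F^n_{J'}\to\Phi\ne0$ and $F_J^n$ stays bounded on $|t|\le R$. Hence $\|F^n\|_*\to0$.

Number the escaping nodes $z_1,\dots,z_q$, and define
$$D_i=\frac{\partial_t-a_i-v_it}{|a_i|+|v_i|},\qquad D^n=D_q^{2^{q-1}}\cdots D_2^2D_1.$$
The operator $D_i$ maps $pe_z$ to $\tilde pe_z$ with $\deg\tilde p\le\deg p+1$. When $z=z_i$, the polynomial $\tilde p$ is a multiple of $p'$. The first $i-1$ factors turn $e_{z_i}$ into $pe_{z_i}$ with $\deg p<2^{i-1}$, and the next factor annihilates it. Thus $D^nF^n=D^nF^n_{J'}$.

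Along a subsequence, the polynomial coefficients of $D^n$ converge, and the limit operator is multiplication by a nonzero polynomial $P$. So $D^nF^n\to P\Phi$ locally uniformly. But $\|F^n\|_*\to0$ implies $D^nF^n\to0$ as distributions on the segment $(-\mathrm i,\mathrm i)$. The nonzero entire function $P\Phi$ would vanish on that segment, which is impossible. ∎

**Lemma 3.** Let $F$ be an $N$-sum with all $\rho(z_i)\le B$. Suppose the nodes in $J$ are at distance at least $\gamma\in(0,1]$ from the others. Then
$$\gamma^{2N-2}\Big|\sum_{i\in J}c_i\Big|\le C(N,B)\,|F|_{2N-2}.$$

*Proof.* We use induction on $N$, with $r=2N-2$. The claim is clear if $J$ is empty or contains every index. Otherwise translate, dilate and split the nodes into two groups as in (3). Here $\lambda\ge\gamma$.

For either group $J'$, Lemma 2(b) gives $|\tilde F_{J'}|_r\le C\lambda^{-r}|F|_r$. The induction hypothesis, applied to $\tilde F_{J'}$, gives
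$$\Big|\sum_{i\in J\cap J'}c_i\Big|\le C(\gamma/\lambda)^{-r}\lambda^{-r}|F|_r.$$
Add the two bounds. ∎

## 3. The inverse inequalities

For $x\in\mathbb C^d$, define
$$F_\nu(x)=\int\exp(\mu^Tx+x^T\Sigma x/2)\,d\nu(\mu,\Sigma).$$
If $\nu$ has at most $N$ atoms and $u$ is a real unit vector, then $t\mapsto F_\nu(tu)$ is an $N$-sum with nodes $\theta_u$. By Lemma 1, the projected density $f_u$ has at most $2N-2$ sign changes. Therefore
$$\|F_\nu(\cdot\,u)\|_*\le\int|f_u|\le4N\,K(\nu).\tag{4}$$

For a real homogeneous polynomial $M$, let $\|M\|$ be its maximum modulus on the real unit sphere. We use the following fact.

**(D)** *Given boundedly many homogeneous polynomials of bounded degree, there is a unit vector $u$ with $|M(u)|\ge c\|M\|$ for each of them.*

To prove it, normalize the nonzero polynomials and restrict them to the span of one maximizer of each. This span has bounded dimension. By compactness, the norm of the product is bounded below there. Take $u$ to maximize the modulus of the product.

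Applied to linear and quadratic forms, (D) lets us also require
$$\rho(\theta_u-\theta'_u)\ge c\,(1\wedge\|\theta-\theta'\|)\tag{5}$$
for boundedly many pairs $\theta,\theta'$.

**Lemma 4.** Let $\nu$ be supported on a set $A$ of at most $N$ parameters. Suppose $J\subset A$ satisfies $\|\theta\|\le2$ on $J$, and $\|\theta-\theta'\|\ge\delta$ for $\theta\in J$, $\theta'\in A\setminus J$. Then
$$|F_{\nu|_J}(x)|\le C(N,\delta)K(\nu)\qquad(x\in\mathbb C^d,\ |x|\le3).$$

*Proof.* Let $M_j$ be the homogeneous part of $F_{\nu|_J}$ of degree $j$. Choose $u$ by (D) for $M_0,\dots,M_{2N-2}$, with (5) holding on $A$. Lemma 2(c) and (4) give $\|M_j\|\le CK(\nu)$ for $j\le2N-2$.

Now apply Lemma 2(a) in every real direction, with $R=34$. This gives $\|M_j\|\le C\,34^{-j}K(\nu)$ for all $j$. Polarization gives $|M_j(x)|\le(2e|x|)^j\|M_j\|$ for complex $x$. Sum over $j$. ∎

**Proposition 5.** Let $\nu$ be a signed measure on a set $A$ of at most $2k$ parameters. Suppose every subset of $A$ of $\kappa$-diameter less than $\delta$ has at most $N\le2k$ points. Then, for every proper nonempty $J\subset A$,
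$$|\nu(J)|\,\kappa(J,A\setminus J)^{2N-2}\le C(k,\delta)K(\nu).$$

*Proof.* By (1), we can choose $\beta>0$ so that $2k\beta<\delta$, and so that $\kappa(o,\theta)\le2k\beta$ implies $\|\theta-o\|\le1/2$. Join two points of $A$ when their $\kappa$-distance is at most $\beta$.

A connected component $Z$ has diameter at most $2k\beta$, so $|Z|\le N$. Make an affine change of coordinates so that $o\in Z$. By (1), Lemma 4 applies to $Z$ with separation $c\beta$.

Choose $u$ satisfying (5) on $Z$. Apply Lemma 3 to $F_{\nu|_Z}(tu)$, with $\gamma=c\,\kappa(J,A\setminus J)$. This gives the stated bound for $\nu(J\cap Z)$. Sum over the components. ∎

We pass to transport with a form of the coarse-graining tree of [HK]. Let $\nu=G-G'$, and let $A$ be the union of the two supports. For any ground metric $\mathsf d$ and any $p\ge1$,
$$W_p^{\mathsf d}(G,G')^p\le C(k,p)\max_{\emptyset\ne J\subsetneq A}|\nu(J)|\,\mathsf d(J,A\setminus J)^p.\tag{6}$$
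To build the coupling, start with singleton clusters and leave common mass in place. Repeatedly merge the two closest clusters $J,J'$, and match as much remaining mass as possible inside their union. This step moves mass at most $|\nu(J)|$. Merge distances are nondecreasing, so this mass travels at most $2k\,\mathsf d(J,J')=2k\,\mathsf d(J,A\setminus J)$. There are fewer than $2k$ merges, which proves (6).

Proposition 5 with $N=2k$ and $\delta=1$, together with (6), proves **the first inequality of Theorem 3**.

If $G\in\mathcal G_{k,d}(k_0,\delta)$, a set of diameter less than $\delta$ contains at most $s=k-k_0+1$ of its atoms. Taking $N=2s$ gives
$$W_1(G,G')\le C\,K(G-G')^{1/(4s-2)}\qquad\text{on }\mathcal G_{k,d}(k_0,\delta).\tag{7}$$

*Remark.* For $d=1$ and bounded parameters, Lemma 3 and (6) bound $(W^\rho_{4k-2})^{4k-2}$ by a constant times the largest difference among the first $4k-2$ moments. So fitting these moments from $O(\varepsilon^{-(8k-4)})$ observations recovers the means to accuracy $\varepsilon$ and the variances to accuracy $\varepsilon^2$, in the transport sense.

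### The second inequality of Theorem 3

Conditioning on a noisy copy of the observation turns Frobenius distance between covariances into distance between means. Half-spaces can then detect it.

Put $r=4k-2$ and $\xi=\mathrm{TV}(P_G,P_{G'})$. By (6), it suffices to prove
$$|\nu(J)|\,\gamma\le C\xi^{1/r},\qquad\text{where }\gamma=\tau(J,A\setminus J).$$
Split $J$ into connected components at a small constant $\tau$-threshold. Each component is at distance at least $c\gamma$ from its complement in $A$, and we may treat them separately. Since $\kappa\le\tau$, after an affine change we may assume that $\|\theta-o\|\le1/2$ on $J$.

Let $Y=X+Z$, where $Z\sim\mathcal N_o$ is independent of $X$. If $X\sim\mathcal N_\theta$, write $p_\theta$ for the density of $Y$. Given $Y=y$, the vector $X$ is Gaussian with parameter
$$\theta(y)=\big(y-Q_\theta(y-\mu),\ I-Q_\theta\big),\qquad Q_\theta=(I+\Sigma)^{-1}.$$
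We claim that for $\theta,\theta''\in J$ and $\theta'\in A\setminus J$,
$$\int\kappa(\theta(y),\theta'(y))^{-2}p_{\theta''}(y)\,dy\le C\,\tau(\theta,\theta')^{-2}.\tag{8}$$

Put $D=Q_{\theta'}-Q_\theta$ and $\sigma=\|D\|_{\rm op}$. Let
$$\ell(y)=|D(y-\mu)+Q_{\theta'}(\mu-\mu')|$$
be the distance between the conditional means. The eigenvalues of $I-Q_\theta$ lie in $[1/3,3/5]$, so (1) gives
$$\kappa(\theta(y),\theta'(y))\ge c\,\big(1\wedge(\ell(y)+\sigma)\big).$$

Take expectations under $p_{\theta''}$, and put $M^2=\mathbb E\ell^2$. Then
$$M^2=\|D(I+\Sigma'')^{1/2}\|_F^2+|D(\mu''-\mu)+Q_{\theta'}(\mu-\mu')|^2.$$
Hence $\|D\|_F\le M$ and $|Q_{\theta'}(\mu-\mu')|\le2M$. If $M\le1/5$, then $Q_{\theta'}\succeq I/5$. Since $\Sigma-\Sigma'=Q_\theta^{-1}DQ_{\theta'}^{-1}$, we then have
$$|\mu-\mu'|+\|\Sigma-\Sigma'\|_F\le CM.$$
Thus $\tau(\theta,\theta')\le CM$, by Pinsker's inequality for small $M$ and trivially otherwise.

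The Gaussian Poincaré inequality gives $\operatorname{Var}\ell\le\frac52\sigma^2$. So $M\le\mathbb E\ell+2\sigma$, and
$$\frac{M}{\ell+\sigma}\le2+\frac{|\ell-\mathbb E\ell|}{\sigma}.$$
The right side has bounded second moment. If $\sigma=0$, then simply $\ell\equiv M$. This proves (8).

Now set
$$\nu_y=\sum_{\theta\in A}\nu(\theta)p_\theta(y)\delta_{\theta(y)},\qquad f(y)=\sum_{\theta\in J}\nu(\theta)p_\theta(y).$$
Let $\gamma(y)$ be the $\kappa$-distance between the images of $J$ and $A\setminus J$ under the injective map $\theta\mapsto\theta(y)$. Proposition 5 gives $|f(y)|\gamma(y)^r\le CK(\nu_y)$. Adjoining $Y$ to $X$ preserves total variation, so $\int K(\nu_y)\,dy\le2\xi$.

With $r'=r/(r-1)\le2$, Hölder's inequality gives
$$|\nu(J)|\le\int|f|\le\Big(\int|f(y)|\gamma(y)^r\,dy\Big)^{1/r}\Big(\int|f(y)|\gamma(y)^{-r'}dy\Big)^{1/r'}\le\frac{C\xi^{1/r}}{\gamma}.$$
The last step uses $|f|\le\sum_{\theta\in J}p_\theta$, Jensen's inequality and (8). ∎

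## 4. Reduction to bounded dimension

Let $\mathcal X_d$ be the vector space of pairs $(\mu,\Sigma)$ with $\Sigma$ symmetric, with norm $\|\cdot\|$. For a subspace $V\subset\mathbb R^d$ with orthogonal projection $\Pi$, put $\theta_V=(\Pi\mu,\Pi\Sigma\Pi)$, viewed as a parameter on $V$. Let $G_V$ be the image of $G$. Define $K_V$ and $\kappa_V$ using only half-spaces whose normal lies in $V$.

**(N)** *For each subspace $S\subset\mathcal X_d$ of dimension $q$, there is $V$ with $\dim V\le2\cdot9^q$ such that $\|\theta_V\|\ge\|\theta\|/2$ on $S$.*

Indeed, take a $1/4$-net of the unit sphere of $S$ with at most $9^q$ points. For each net point $(\mu,\Sigma)$, put into $V$ the vector $\mu$ and an eigenvector attaining $\|\Sigma\|_{\rm op}$.

Fix $m=k+(k+1)^2(2k+2)$. The next argument uses Tverberg's theorem as Knill, Laflamme and Viola [KLV] did for quantum codes.

**Lemma 6.** Given $k$ vectors and $k$ symmetric matrices $\Sigma_i$, every subspace $U$ of dimension $m$ contains a subspace $E$ of dimension $2k+2$ with the following properties. It is orthogonal to the given vectors, and on it each form $x^T\Sigma_ix$ is a multiple of $|x|^2$.

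*Proof.* Successively choose $(k+1)(2k+2)$ unit vectors $f_j\in U$. Each is taken orthogonal to the given vectors and to all earlier $f_l$ and $\Sigma_if_l$. There are always fewer than $m$ constraints.

Tverberg's theorem [Tv] says that $(k+1)(q-1)+1$ or more points of $\mathbb R^k$ can be partitioned into $q$ groups whose convex hulls meet. Apply it with $q=2k+2$ to the points $(f_j^T\Sigma_if_j)_{i\le k}$. In each group, write the common point with convex weights $\lambda_j$, and form $\sum\sqrt{\lambda_j}f_j$.

These $2k+2$ vectors are orthonormal. They are also orthogonal for each $\Sigma_i$, and each form takes the same value on all of them. Let $E$ be their span. ∎

**Lemma 7.** Let $\mathcal A\subset\mathcal X_d$ be bounded. Suppose that for every real $x$ with $|x|\le1$ and every $m$-dimensional $U\subset\mathbb R^d$, there is a unit vector $u\in U$ with
$$|u\cdot(\mu+\Sigma x)|\le1\qquad\text{for all }(\mu,\Sigma)\in\mathcal A.$$
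Then $\mathcal A$ lies within distance $C(m)$ of a subspace of dimension less than $m^2$.

*Proof.* Put $q=m^2$ and $L_x(\mu,\Sigma)=\mu+\Sigma x$.

*Step 1. If $T\subset\mathcal X_d$ has dimension $q$, then $L_x|_T$ has rank at least $m$ for some $|x|<1$.*

We use the standard perturbation argument for locally linearly dependent operators (compare [BŠ]). Let the maximal rank $p$ over $|x|<1$ be attained at $x$. Choose $\theta_1,\dots,\theta_p\in T$ whose images form a basis of $E=L_xT$.

Let $\theta=(\mu,\Sigma)\in T$ satisfy $L_x\theta=0$, and let $y\in\mathbb R^d$. For small $t\ne0$ we have $L_{x+ty}(\theta/t)=\Sigma y$. By maximality of $p$, this vector and the vectors $L_{x+ty}\theta_j$ are linearly dependent. Letting $t\to0$ gives $\Sigma y\in E$.

So $\Sigma$ is symmetric with range in $E$, and it determines $\mu=-\Sigma x$. Hence $q\le p+p(p+1)/2$, which forces $p\ge m$.

*Step 2. For every such $T$, there are $|x|\le1$ and an $m$-dimensional $U$ such that*
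$$\sup_{\theta\in T,\ \|\theta\|\le1}u\cdot L_x\theta\ge c(m)\qquad\text{for every unit }u\in U.\tag{9}$$

For $x,u\in V$, the number $u\cdot L_x\theta$ depends only on $\theta_V$. So by (N) we may assume $d\le2\cdot9^q$. Give $\mathcal X_d$ a Euclidean structure. The maximum over $|x|\le1$ of the $m$th singular value of $L_x|_T$ is continuous in $T$, and it is positive by Step 1. It is therefore bounded below on the compact Grassmannian. Take $U$ to be spanned by the first $m$ left singular vectors at a maximizing $x$.

*Step 3. Greedy selection.*

Let $S_0=\{0\}$ and $\gamma_j=\sup_{a\in\mathcal A}\operatorname{dist}(a,S_{j-1})$. Choose $a_j\in\mathcal A$ at distance at least $\gamma_j/2$ from $S_{j-1}$, and put $S_j=S_{j-1}+\mathbb Ra_j$. We must bound $\gamma_q$, and may assume it is positive.

For $\theta=\sum_{j\le q}c_ja_j$, taking the distance to $S_{j-1}$ gives
$$\|\theta\|\ge\gamma_j\Big(\tfrac12|c_j|-\sum_{l>j}|c_l|\Big).$$
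Since $\gamma_j\ge\gamma_q$, downward induction on $j$ yields $\sum|c_j|\le3^q\|\theta\|/\gamma_q$.

Take $x$ and $U$ from Step 2 for $T=S_q$, and take $u$ from the hypothesis. Then (9) gives $c(m)\le3^q/\gamma_q$. ∎

Now fix $k,k_0,\delta$, and write $\mathcal G=\mathcal G_{k,d}(k_0,\delta)$.

**Proposition 8.** For every $G_0\in\mathcal G_{k,d}$ and $\eta>0$, there is a subspace $V=V(G_0,\eta)$ of dimension at most $C(k)$ such that, for all $G,G'\in\mathcal G$,
$$W_1(G,G')\le C\big[\eta+K(G-G_0)+K(G'-G_0)\big]^{1/(2s)}+C\,K_V(G-G')^{1/(4s-2)}.$$

*Proof.* Choose a constant $b>0$ such that $(2k+1)b\le1/2$ and the ball $\|\theta-o\|\le(2k+1)b$ has $\kappa$-diameter less than $\delta$.

**Step 1: atoms near one atom of $G_0$.** Fix an atom of $G_0$, and change coordinates so that it equals $o$. Let $\mathcal A$ be the set of all vectors
$$\Big(\frac{w}{\eta+K(G-G_0)}\Big)^{1/(2s)}\theta,$$
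where $G\in\mathcal G$ and $\theta$ is an atom of $G$ with weight $w$ and $\|\theta-o\|\le b$. This set is bounded. We show that it satisfies the hypothesis of Lemma 7, up to a constant factor.

Let $x$ and $U$ be given. Denote the atoms of $G_0$ by $(\mu_j^0,\Sigma_j^0)$. Apply Lemma 6 to the vectors $\mu_j^0+\Sigma_j^0x$ and the matrices $\Sigma_j^0$, and fix a unit vector $u\in E$. This choice does not depend on $G$.

Let $G\in\mathcal G$ have atoms $(\mu_j,\Sigma_j)$ and weights $w_j$, and put $\nu=G-G_0$. Since $\dim E=2k+2$, there is a unit vector $u'\in E$ orthogonal to $u$, to every $\mu_j+\Sigma_jx$, and to every $\Sigma_ju$. Set
$$y=u+\mathrm iu'.$$
Along the complex line $x+ty$, the Laplace transform of an atom $(\mu,\Sigma)$ is
$$\exp(\mu^Tx+x^T\Sigma x/2)\ \exp\big(t\,y^T(\mu+\Sigma x)+t^2\,y^T\Sigma y/2\big).$$
For an atom of $G_0$ this is constant in $t$, by the choice of $E$ and because $y^Ty=0$. For an atom of $G$ it is a positive multiple of $e_{z_j}(t)$, with the **real** node
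$$z_j=\big(u\cdot(\mu_j+\Sigma_jx),\ \ u^T\Sigma_ju-u'^T\Sigma_ju'\big).$$

One of the shells $lb<\|\theta-o\|\le(l+1)b$, with $1\le l\le2k$, contains no atom of $G$ or $G_0$. Let $J$ be the set of their atoms with $\|\theta-o\|\le lb$. It contains at most $s$ atoms of $G$. Therefore
$$F(t)=F_{\nu|_J}(x+ty)$$
is an $(s+1)$-sum with bounded nodes. All the atoms of $G_0$ in $J$ have merged into a single term with node $0$. Each atom of $G$ in $J$ contributes a positive coefficient, at least $cw_j$. Lemma 4 gives $\|F\|_1\le CK(\nu)$.

Fix an atom $j$ of $G$ in $J$ with $z_j\ne0$. Between $0$ and $\rho(z_j)$, the values of $\rho$ at the nodes leave a gap of length at least $\rho(z_j)/s$. The nodes beyond this gap include $z_j$, and all their coefficients are positive. Lemma 3 with $N=s+1$ gives
$$w_j\,|u\cdot(\mu_j+\Sigma_jx)|^{2s}\le w_j\,\rho(z_j)^{2s}\le CK(\nu).$$
This is the required hypothesis.

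Lemma 7 now provides a subspace $S\subset\mathcal X_d$ of dimension less than $m^2$, independent of $G$, such that
$$\operatorname{dist}(\theta,S)\le C\Big(\frac{\eta+K(G-G_0)}{w}\Big)^{1/(2s)}\tag{10}$$
for every atom $\theta$ of $G\in\mathcal G$ with weight $w$ and $\|\theta-o\|\le b$.

**Step 2: choice of $V$.** For each atom of $G_0$, take the space $S$ from Step 1 and the space of normal vectors that (N) assigns to it. Express these normals in the original coordinates. For each pair of atoms of $G_0$, also take the normal of a half-space attaining their $\kappa$-distance. Let $V$ be the span of all these vectors, enlarged to a line if it is zero. Its dimension is at most $C(k)$.

Choose a constant $\beta\in(0,\delta/8]$ such that $\kappa(o,\theta)\le4\beta$ implies $\|\theta-o\|\le b$. Put
$$\bar\eta=\eta+K(G-G_0)+K(G'-G_0).$$
Call an atom of $G$ or $G'$ *remote* if its $\kappa$-distance from every atom of $G_0$ exceeds $\beta$. By the first inequality of Theorem 3, a remote atom has weight at most $C\bar\eta$.

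We claim that atoms $\theta$ of $G$ and $\theta'$ of $G'$, with weights $w$ and $w'$, satisfy
$$\kappa(\theta,\theta')\le C\kappa_V(\theta,\theta')+C\Big(\frac{\bar\eta}{w\wedge w'}\Big)^{1/(2s)}.\tag{11}$$
If either atom is remote, this follows from $\kappa\le1$. Otherwise they lie within $\beta$ of atoms $\theta_0$ and $\theta_0'$ of $G_0$.

If $\kappa(\theta_0,\theta_0')\ge3\beta$, then $\kappa_V(\theta,\theta')\ge\beta$, and (11) holds. In the remaining case, both atoms are within $4\beta$ of $\theta_0$. Use the coordinates of Step 1 for $\theta_0$. Then (N) gives
$$\|\theta-\theta'\|\le2\|(\theta-\theta')_V\|+3\operatorname{dist}(\theta-\theta',S).$$
Now (1) and (10) prove (11).

**Step 3: transport.** Lift an optimal coupling of $G_V$ and $G'_V$ to a coupling $\pi$ of $G$ and $G'$. We have
$$\int(w\wedge w')^{-1/(2s)}\,d\pi\le\int(1/w+1/w')\,d\pi\le2k.$$
Integrating (11) gives
$$W_1(G,G')\le C\,W_1(G_V,G_V')+C\bar\eta^{1/(2s)}.$$

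Since $W_1\le1$, we may assume that $\bar\eta$ is below a small constant. Then no atom of weight at least $\delta$ is remote. For two atoms that are not remote, $\kappa_V\ge\kappa-4\beta$. Hence $G_V$ and $G'_V$ belong to $\mathcal G_{k,\dim V}(k_0,\delta/2)$. Applying (7) to them finishes the proof. ∎

## 5. The estimator

We may assume $n\ge2$. Split the sample into two halves, with empirical measures $\mathbb P_1$ and $\mathbb P_2$. We use the standard VC bound [Ve, §8.3]: for $n$ observations from any law on $\mathbb R^p$, the expected largest empirical error over half-spaces is at most $C\sqrt{p/n}$.

Fix a countable $W_1$-dense subset of $\mathcal G$. Below, to *minimize* means to take the first element of this subset whose value is within $n^{-1/2}$ of the infimum. This makes all choices measurable. Since $K(G-G')\le W_1(G,G')$, the infimum is the same as over all of $\mathcal G$.

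1. Let $G_0$ minimize $\sup_H|P_{G'}(H)-\mathbb P_1(H)|$ over $G'$.
2. Let $V=V(G_0,\sqrt{d/n})$.
3. Let $\hat G$ minimize
$$L(G')=d^{-1/2}K(G'-G_0)+\sup_{H\text{ with normal in }V}|P_{G'}(H)-\mathbb P_2(H)|.$$

Let $G\in\mathcal G$ be the true measure. The VC bound gives $\mathbb EK(G-G_0)\le C\sqrt{d/n}$. The space $V$ has bounded dimension and is independent of $\mathbb P_2$, so $\mathbb EL(G)\le Cn^{-1/2}$. The same bound then holds for $\mathbb EL(\hat G)$. Consequently
$$\mathbb EK(\hat G-G_0)\le\sqrt d\ \mathbb EL(\hat G)\le C\sqrt{d/n},$$
$$\mathbb EK_V(\hat G-G)\le\mathbb E[L(\hat G)+L(G)]\le Cn^{-1/2}.$$
Proposition 8 and Jensen's inequality give
$$\mathbb EW_1(\hat G,G)\le C(d/n)^{1/(4s)}+Cn^{-1/(8s-4)}.$$

The same construction works on any subclass of $\mathcal G$. With (1), this covers the bounded subclass in Theorem 1.

Finally, every measure in a small $W_1$-ball around $G_*$ has an atom of weight bounded below near each atom of $G_*$. Such a ball therefore lies in some $\mathcal G_{k,d}(k_0,\delta)$. All the upper bounds are proved.

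## 6. Lower bounds

Gandhi and Borns-Weil [GB] showed that $4k-2$ moments can be necessary to identify a mixture. For our loss we need a matching pair whose *means* differ, because after rescaling, differences in variance contribute only at second order.

**Lemma 9.** For every $s\ge2$ there is a $2s$-sum $F=O(t^{4s-2})$ with $s$ positive and $s$ negative coefficients, in which one node has a first coordinate different from those of all the other nodes.

*Proof.* By induction on $N$, we construct an $N$-sum $F$ with three properties:

* its nodes are distinct, and $c_i$ has sign $(-1)^{i-1}$;
* $F=O(t^{2N-2})$;
* the map from its $3N$ parameters to its first $2N-2$ Taylor coefficients has surjective derivative at $F$.

Start with $F=1$. Given such an $N$-sum, put $r=2N-2$. Lemma 1 gives $[t^r]F\ne0$.

Let $h_j(\alpha)=[t^j]e^{\alpha t-t^2/2}$, a multiple of the $j$th Hermite polynomial. The polynomial $h_{r+1}$ has $r+1$ simple real zeros, symmetric about the origin. Its derivative $h_r$ alternates in sign along them. Choose a zero $\alpha$ such that
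$$c_*=-[t^r]F/h_r(\alpha)$$
has sign $(-1)^N$. For $N=1$, the zero $\alpha=0$ works. For $N\ge2$, both signs are available. For $N\ge3$, both are available with $\alpha>0$, and we then choose $\alpha>0$.

Add to $F$ the term $c\lambda^re_z$, where $z=(\alpha/\lambda+b,\,-1/\lambda^2)$. Its $j$th Taylor coefficient is
$$c\,\lambda^{r-j}h_j(\alpha+b\lambda).$$
For $j\le r+1$ this is a polynomial in $(c,b,\lambda)$, because $h_{r+1}(\alpha)=0$. At $\lambda=0$ it equals $0$ for $j<r$, equals $ch_r(\alpha)$ for $j=r$, and equals $cbh_r(\alpha)$ for $j=r+1$.

So at $\lambda=0$, $c=c_*$ and a suitable $b$, the first $r+2$ coefficients of the enlarged sum vanish. Their derivative with respect to the old parameters and $(c,b)$ is block triangular and surjective. For small $\lambda>0$, the implicit function theorem gives a nearby solution at which the derivative is still surjective. The signs are preserved and the nodes are distinct. This completes the induction.

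In the last step $N=2s-1\ge3$, so $\alpha>0$. For small $\lambda$, the new node has strictly the largest first coordinate. ∎

For a fixed sum $F=\sum c_ie_{(a_i,v_i)}=O(t^r)$, put
$$f_\varepsilon=\sum c_i\varphi_{(\varepsilon a_i,\,1+\varepsilon^2v_i)},\qquad\varphi=\varphi_{(0,1)}.$$
The Laplace transform of $f_\varepsilon$ is $e^{t^2/2}F(\varepsilon t)$. For small $\varepsilon$, Parseval's identity for Hermite polynomials gives
$$\int\frac{f_\varepsilon^2}{\varphi}=\sum_{j\ge r}j!\,\varepsilon^{2j}([t^j]F)^2\le C\varepsilon^{2r}.\tag{12}$$
Here we used $j!\,([t^j]F)^2\le C^{j+1}$, which follows from Cauchy's estimate on the circle of radius $\sqrt j$.

**The term $n^{-1/(8s-4)}$.** Take $F$ from Lemma 9. Translate its nodes so that all $v_i\ge1$, and scale it so that its positive coefficients sum to one. The negative coefficients then sum to $-1$. Fix a unit vector $u$. The positive and negative parts define $s$-atomic probability measures $G_\varepsilon^+$ and $G_\varepsilon^-$, with atoms
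$$(\varepsilon a_iu,\ I+\varepsilon^2v_iuu^T).$$
The distinguished node and (1) give $W_1(G^+_\varepsilon,G^-_\varepsilon)\ge c\varepsilon$.

Completing the square shows that
$$\varphi_{(\varepsilon a,\,1+\varepsilon^2v)}\ge(1+\varepsilon^2v)^{-1/2}e^{-a^2/(2v)}\varphi.$$
So both mixture densities along $u$ are at least $c\varphi$. The coordinates orthogonal to $u$ are independent standard Gaussians under both laws. By (12),
$$\chi^2(P_{G_\varepsilon^+}\,\|\,P_{G_\varepsilon^-})\le C\varepsilon^{8s-4}.$$
Le Cam's two-point method with $\varepsilon=cn^{-1/(8s-4)}$ gives the lower bound.

For $s=k$, the same pair has $K\le\mathrm{TV}\le C\varepsilon^{4k-2}$ and $W_1\ge c\varepsilon$. This proves the optimality statement in Theorem 3.

**The term $(d/n)^{1/(4s)}$.** This bound is due to Bui [Bui], building on [WY]. We include the short argument. Let $(x_i,w_i)_{i\le s}$ be the Gauss–Hermite rule for the standard normal law. It is exact through degree $2s-1$, so $\sum w_ie_{(x_i,-1)}-1=O(t^{2s})$.

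Let $G_u$ put weight $w_i$ on $(\varepsilon x_iu,\ I-\varepsilon^2uu^T)$. By (12),
$$\mathrm{KL}(P_{G_u}\,\|\,\mathcal N_o)\le C\varepsilon^{4s}.$$
For $d$ above an absolute constant, there are $e^{cd}$ unit vectors with pairwise $|u\cdot u'|\le1/2$. Each nonzero mean of $G_u$ is at distance at least $c\varepsilon$ from the line $\mathbb Ru'$. Hence $W_1(G_u,G_{u'})\ge c\varepsilon$.

Fano's inequality with $\varepsilon=c\,(1\wedge d/n)^{1/(4s)}$ gives the bound. For bounded $d$, this term is dominated by the previous one.

**The classes in Theorems 1 and 2.** For $s=k$ and small $\varepsilon$, both constructions lie in the bounded subclass of Theorem 1.

For $k_0>1$, give the constructed measures total weight $1/k_0$, and add $k_0-1$ fixed distant atoms of weight $1/k_0$ each. The resulting measures belong to $\mathcal G_{k,d}(k_0,k^{-2})$. By convexity, the Kullback–Leibler divergences do not increase. By Kantorovich duality, the $W_1$ distances are multiplied by $1/k_0$.

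For the local statement, replace one atom of $G_*$ by an affine copy of $G^\pm_\varepsilon$ with the same total weight. These measures tend to $G_*$ as $\varepsilon\to0$, so the two-point bound applies in every fixed ball around $G_*$.

This completes the proofs of Theorems 1, 2 and 3. ∎
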